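\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Xt}{\widetilde{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\lot}{\otimes^{\mathbf{L}}}
\newcommand{\sSCM}{\underline{\underline{\mathrm{SCM}}}}
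\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Singularity Categories and Dual Graphs]{The Singularity Category of a Rational Surface Singularity Determines its Dual Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that two rational surface singularities with equivalent singularity categories have the same dual graph, including the self-intersection numbers. No Gorenstein hypothesis is made, and the equivalence need not lift to dg enhancements. Thus the singularity category determines the link and the stable category of special CM modules, and it determines every quotient surface singularity up to isomorphism.
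\end{abstract}
\maketitle

\section{Introduction}
For a Kleinian singularity $R$, the minimal resolution can be read off from the singularity category $\Dsg(R)=\Db(\md R)/\mathrm{K}^{\mathrm b}(\proj R)$. By Buchweitz \cite{Bu} this is the stable category of Cohen--Macaulay (=CM) modules, and by Auslander's form of the McKay correspondence \cite{Au} its Auslander--Reiten quiver is the double of the dual graph. This is the model for later reconstruction results. Hua and Keller \cite{HK} showed that an isolated hypersurface singularity of given dimension is determined by its dg singularity category, and Kalck \cite{K2} described what happens when the dimension varies.

Rational surface singularities which are not Kleinian are not Gorenstein, and for them these methods do not apply. The category $\Dsg(R)$ is neither Hom-finite nor Krull--Schmidt, so there is no quiver to look at. For this reason Iyama and Wemyss \cite{IW} introduced a substitute, the stable category $\sSCM(R)$ of special CM modules, and asked whether it is related to $\Dsg(R)$. Their category was later identified with the singularity category of the surface obtained by contracting the $(-2)$-curves \cite{IKWY} (see also \cite{Ue}), so it records these curves and no others. On the other hand $\Dsg(R)$ is known to forget a great deal. For cyclic quotients it is also the singularity category of a finite dimensional algebra \cite{KK}, and for $\frac14(1,1)$ it is that of a threefold \cite{K1}.

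In this paper we show that it nevertheless remembers the whole dual graph. \emph{If $R$ is a rational surface singularity, $R'$ is a normal surface singularity, and $\Dsg(R)$ is triangle equivalent to $\Dsg(R')$, then $R'$ is rational and the two minimal resolutions have isomorphic weighted dual graphs} (Theorem~\ref{main}). It follows that $\Dsg(R)$ determines $R$ whenever $R$ is taut, and in particular for all quotients by finite subgroups of $\mathrm{GL}(2,\mathbb{C})$. It also determines $\sSCM(R)$, which gives an answer to the question of \cite{IW}. The converse of the theorem is false (Example~\ref{cross}), and we do not decide in general when two singularities with the same graph have equivalent categories.

The difficulty is that an equivalence does not permute the modules attached to the exceptional curves. Even the shift replaces them by large direct sums. What an equivalence does give is a linear map between the lattices of exceptional cycles which commutes with the syzygy operator, and in \S3 we show that this map respects the sequence of blow-ups resolving $R$. The main step, in \S4, is to prove that it preserves a large part of the intersection form. There is no Euler form on $\Dsg(R)$, and we use instead the filtration of cyclic homology by pole order along the exceptional divisor of the first blow-up. In \S5 we recover the individual curves from the form, and glue the successive blow-ups together.

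\section{Conventions and Background}
Throughout, $k$ is an algebraically closed field of characteristic zero, and all functors are $k$-linear. Modules are right modules, and dg functor means quasi-functor. A \emph{normal surface singularity} is a non-regular complete local normal $k$-algebra of dimension two with residue field $k$. Unless stated otherwise $R$ and $R'$ are rational ones, and notation for $R'$ carries a prime.

Let $\Xt\to\Spec R$ be the minimal resolution, with exceptional curves $\{E_i\}_{i\in I}$. We give $L=\bigoplus\ZZ E_i$ the positive definite form $(x,y)=-x\cdot y$, and write $E_i^*$ for the dual basis of $L^*\subset L_\QQ$. Call $x$ \emph{antinef} if $(x,E_i)\ge0$ for all $i$. Put $\kappa(x)=K_{\Xt}\cdot x$, so that $\kappa(E_i)\geq0$, and put $\chi(x)=\frac12((x,x)-\kappa(x))$, so that
\[
\chi(x+y)=\chi(x)+\chi(y)+(x,y).
\]
The fundamental cycle $Z=\sum r_iE_i$ is the smallest non-zero antinef element of $L$. By Artin \cite{Ar} we have $\chi(x)\ge1$ for all $0<x\in L$, and $\chi(Z)=1$. Set
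\[
d_i=(Z,E_i),\qquad e=(Z,Z)=\kappa(Z)+2,\qquad I_0=\{i\in I: d_i>0\}.
\]

The blow-up $Y$ of the maximal ideal is normal with rational singularities, and $g\colon\Xt\to Y$ contracts exactly the $E_i$ with $i\notin I_0$ \cite{Ty,Li}. Let $\iota\colon C\to Y$ be the exceptional divisor and put $\cO(1)=\cO_Y(-C)$. Then $g^*C=Z$, $H^0(\cO_C)=k$ and $H^1(\cO_C)=0$. The components $C_i\cong\mathbb{P}^1$ of $C$, indexed by $I_0$, have multiplicity $r_i$ and degree $d_i$.

The letter $q$ always denotes a singular point of $Y$. These points correspond to the connected components $T_q$ of $I\setminus I_0$. We write $R_q$ for the completed local ring and $L_q\subset L$ for its lattice. There is an orthogonal decomposition
\begin{equation}\label{decomp}
L_\QQ=\QQ Z\oplus U\oplus\bigoplus_q(L_q)_\QQ,\qquad\text{where }\ \QQ Z\oplus U=\bigoplus_{i\in I_0}\QQ E_i^*.
\end{equation}
Blowing up repeatedly gives a finite rooted tree of infinitely near singular points $p$, whose root $0$ is $R$ itself. Each $p$ has a graph $T_p\subset I$, a fundamental cycle $Z_p$, a multiplicity $e_p$ and a \emph{layer} $I_p=\{i\in T_p:(Z_p,E_i)>0\}$. The layers partition $I$, and the $Z_p$ are pairwise orthogonal. Neither $Z_p$ nor $e_p$ increases as we move away from the root.

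Let $\cD\subset\Db(\coh\Xt)$ be the dg category of complexes with no hypercohomology, and let $\cN=\cD\cap\coh\Xt$ be its heart. This is a length category with simple objects $S_i=\cO_{E_i}(-1)$. Thus $K_0(\cN)=L$, and the Euler form of $\cD$ is $(-,-)$. The duality $\DD=\mathbf{R}\mathcal{H}om(-,\omega_{\Xt})[1]$ preserves $\cN$ and fixes each $S_i$. For $T\subset I$ let $\cN(T)$ be the Serre subcategory generated by $\{S_i\}_{i\in T}$. It is the product of the categories $\cN$ for the rational singularities obtained by contracting the components of $T$.

\begin{thm}[\cite{Wu}, {\cite[\S3]{VdB}}, {\cite[\S2]{IW}}]\label{tilt}
There are globally generated vector bundles $\cM_i$ on $\Xt$, of rank $r_i$, with $c_1(\cM_i)\cdot E_j=\delta_{ij}$ and $H^1(\cM_i^\vee)=0$, such that the following hold.\\
\textnormal{(1)} The modules $M_i^*=H^0(\cM_i^\vee)$, which are the duals of the special CM modules, are the non-free indecomposable objects in the category $\Omega\CM(R)$ of syzygies of CM modules.\\
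\textnormal{(2)} The bundle $\cO\oplus\bigoplus\cM_i^\vee$ is tilting, with endomorphism ring $\Lambda=\End_R(R\oplus\bigoplus M_i^*)$. The derived equivalence restricts to $\cN\simeq\md\Gamma$, where $\Gamma=\underline{\End}_R(\bigoplus M_i^*)$.\\
\textnormal{(3)} The bundle $\cO\oplus\bigoplus_{i\in I_0}\cM_i^\vee$ is the pullback of a tilting bundle on $Y$.
\end{thm}

We write $P_i$ for the projective cover of $S_i$ in $\cN$, and $P_J=\bigoplus_{i\in J}P_i$. We identify $K_0(\proj\Gamma)$ with $L^*$ by $P_i\mapsto E_i^*$. The class of $P_i$ in $K_0(\cN)=L$ is denoted by $[P_i]$.

By Kalck and Yang \cite{KY}, the derived quotient of $\Lambda$ by the idempotent corresponding to $R$ is a dg algebra $B$ in non-positive degrees with $H^0(B)=\Gamma$, and $\cD$ is the category of dg $B$-modules with finite dimensional total cohomology. Finally, $\Dsg(R)$ is the stabilization of $\underline{\md}\,R$ with respect to $\Omega$ \cite{KV}, \cite[3.9]{Be}. Since $\proj\Gamma$ is the stable category of $\Omega\CM(R)$, this gives the following.

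\begin{thm}\label{stab}
Every object of $\Dsg(R)$ is isomorphic to $P[a]$ for some $P\in\proj\Gamma$ and $a\ge0$. The functor $\Omega$ induces $[-1]$, and for $P,Q\in\proj\Gamma$ we have
\[
\Hom_{\Dsg(R)}(P,Q)=\varinjlim_n\Hom_\Gamma(\Omega^nP,\Omega^nQ).
\]
\end{thm}

\section{Syzygies and Shift Equivalences}
We first describe $\Omega$ in terms of $\cD$. Put $\Theta=\Gamma\lot_B\Gamma$, so that
\[
\RHom_\Gamma(X\lot_\Gamma\Theta,X')=\RHom_{\Xt}(X,X')\qquad\text{for }X,X'\in\cN.
\]
Taking $X$ and $X'$ simple shows that the minimal projective bimodule resolution of $\Theta$ is finite dimensional and lies in degrees $0,-1,-2$. Taking $X=\Gamma$ and $X'$ injective shows that $H^0(\Theta)=\Gamma$ and $H^{-1}(\Theta)=0$. Hence, with $W=H^{-2}(\Theta)=H^{-1}(B)$, there is an exact sequence of bimodules
\begin{equation}\label{res}
0\to W\to Q_2\to Q_1\to Q_0\to\Gamma\to0
\end{equation}
in which the $Q_j$ are projective. Let $\delta\colon\Gamma\to W[3]$ be its class. The bimodule $W$ is projective on each side, and we also write $W$ for the exact functor $-\otimes_\Gamma W$. By construction
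\begin{equation}\label{ext2}
\Ext^2_{\Xt}(P,X)=\Hom(W(P),X)\qquad\text{for }P\in\proj\Gamma,\ X\in\cN.
\end{equation}

\begin{lemma}\label{WOmega}
\textnormal{(1)} On $\proj\Gamma$ we have $W\cong\Omega$.\\
\textnormal{(2)} $W$ acts on $L$ and on $L^*$ through the same self-adjoint operator on $L_\QQ$, and $(1+W)E_i^*=[P_i]$.
\end{lemma}
\begin{proof}
(1) Let $M\in\Omega\CM(R)$ correspond to $P\in\proj\Gamma$. Applying $\Hom_R(R\oplus\bigoplus M_i^*,-)$ to $0\to\Omega M\to R^a\to M\to0$ gives a projective resolution of $P$ over $\Lambda$. Hence $\Ext^2_\Lambda(P,X)=\Hom(\Omega P,X)$ naturally, and we compare with \eqref{ext2}.\\
(2) On $K_0(\proj\Gamma)$ the formula follows from \eqref{ext2}. Computing $\RHom_{\Xt}(X,\DD P_i)$ by means of $\Theta$ gives $((1+W)x,E_i^*)=(x,[P_i])$ for the action on $L$. So the two actions are adjoint. They coincide because the Cartan matrix is symmetric: $[P_j:S_i]=[\DD P_j:S_i]=[P_i:S_j]$.
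\end{proof}

\begin{prop}\label{structure}
\textnormal{(1)} If $i\in I_0$ then $P_i=\cM_i^\vee|_Z=\mathbf{L}g^*\iota_*\cV_i$, where $\cV_i$ is a vector bundle of rank $r_i$ on $C$ with no cohomology.\\
\textnormal{(2)} $W$ preserves $\cN(T_q)$, and restricts there to the functor $W_q$ of $R_q$.\\
\textnormal{(3)} On $L_\QQ$ we have $Wx=-x+\sum_p(Z_p,x)Z_p$. In particular the functor $W$ is faithful, and the eigenvalues other than $-1$ are the numbers $e_p-1$.
\end{prop}
\begin{proof}
We have $P_i=\cM_i^\vee/\mathcal F_i$, where $\mathcal F_i$ is the subsheaf generated by global sections. Similarly the largest quotient of $P_i$ in $\cN(I\setminus I_0)$ is $\overline P_i=\cM_i^\vee/\mathcal G_i$, where $\mathcal G_i$ is the image of $g^*g_*\cM_i^\vee$. The sheaf $\cM_i^\vee|_Z$ has no $H^1$ and Euler characteristic $r_i-r_i=0$, so every section of $\cM_i^\vee$ vanishes on $Z$. Further $H^1(Y,g_*\cM_i^\vee)=0$, so $(g_*\cM_i^\vee)(1)$ is globally generated by Castelnuovo--Mumford regularity. Therefore
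\begin{equation}\label{FG}
\mathcal F_i=\mathcal G_i(-Z).
\end{equation}
(1) Here $\mathcal G_i=\cM_i^\vee$ by Theorem~\ref{tilt}(3), so this follows from \eqref{FG}.\\
(2) Trivialize $\cO(-Z)$ near $T_q$. For $X\in\cN(T_q)$ we get isomorphisms
\[
\Ext^2(P_i,X)=\Ext^1(\mathcal F_i,X)\cong\Ext^1(\mathcal G_i,X)=\Ext^2(\overline P_i,X),
\]
natural in $X$ and in $\cM_i^\vee$. By \eqref{ext2}, the right adjoint of $W$ restricts to the right adjoint of $W_q$. By Lemma~\ref{WOmega}(2), $W$ acts on $L$ in the same way as its right adjoint, so it too preserves $\cN(T_q)$. The claim follows by uniqueness of adjoints.\\
(3) The formula holds for $x=E_i^*$ with $i\in I_0$, since $[P_i]=r_iZ$ by (1). It holds on each $L_q$ by (2) and induction.
\end{proof}

The next definition is modelled on shift equivalence of matrices \cite{Wi}, and is close to Wang's singular equivalence of Morita type with level \cite{Wa}.

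\begin{defin}
A dg functor $F\colon\cD\to\cD'$ is \emph{admissible} if it is t-exact and has a t-exact right adjoint $F^R$. It is a \emph{shift equivalence} from $R$ to $R'$ if further there are an admissible $G\colon\cD'\to\cD$ and $n\geq0$ such that, as functors on the hearts,
\[
FW\cong W'F,\qquad GW'\cong WG,\qquad GF\cong W^n,\qquad FG\cong W'^n.
\]
\end{defin}

An admissible functor preserves projective objects of the heart. It acts on $L$ and on $L^*$ through the same map $L_\QQ\to L'_\QQ$, since both actions are adjoint to that of $F^R$ on $L'$. For a shift equivalence this map conjugates $W$ to $W'$, so $e=e'$. It also induces a bijection $L^*/L\to L'^*/L'$, because $W$ acts on $L^*/L$ by $-1$.

\begin{prop}\label{lift}
If there is an equivalence $\Dsg(R)\simeq\Dsg(R')$ which commutes with the shift, then there is a shift equivalence from $R$ to $R'$.
\end{prop}
\begin{proof}
\emph{Step 1.} Since $\Gamma$ is finite dimensional, an algebra map from $\Gamma$ to one of the colimits in Theorem~\ref{stab} factors through a finite stage, and so does an isomorphism between two such maps. So, after composing with shifts, the equivalence and its inverse come from functors $F\colon\proj\Gamma\to\proj\Gamma'$ and $G\colon\proj\Gamma'\to\proj\Gamma$ which satisfy the four relations. Extend them to right exact functors on the hearts.

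As $W$ is exact and faithful, Theorem~\ref{stab} shows that a three-term complex in $\proj\Gamma$ is exact if and only if $\Hom_{\Dsg(R)}(X,-)$ makes it exact for all $X$. Thus $F$ and $G$ preserve exact sequences of projectives, and so they are exact. Write $F=-\otimes_\Gamma\sM$, where $\sM$ is projective on each side, and denote tensor products of bimodules by juxtaposition. By symmetry it suffices to show that $\sM W'^n$ is induced by an admissible functor for $n\gg0$.

\emph{Step 2.} A \emph{lift} of $\sM$ is a dg $B$-$B'$-bimodule $\widetilde\sM$ which lies in $\add B'$ as a right module and has $H^0(\widetilde\sM)=\sM$. To give one is to lift $B\to\End_{\Gamma'}(\sM)$ through the Postnikov tower of $\mathbf{R}\End_{B'}(\widetilde\sM)$. The stages of this tower are square-zero extensions by $\Gamma$-bimodules, and the obstructions lie in the groups $\HH^j(B,-)=\Ext^j(\Theta,-)$ with $j\ge3$. These vanish by \eqref{res}, so every partial lift extends.

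A lift gives a morphism
\[
\Theta\sM=\Gamma\lot_B\widetilde\sM\lot_{B'}\Gamma'\longrightarrow\sM\lot_{B'}\Gamma'=\sM\Theta'
\]
of perfect complexes of bimodules. It is the identity on $H^0$. On $H^{-2}$ it is a map $\gamma\colon W\sM\to\sM W'$, which up to sign is the action of $H^{-1}(B)$ on $H^0(\widetilde\sM)$. Thus $\gamma$ has perfect cone, and
\begin{equation}\label{compat}
\gamma[3]\circ\delta\sM=\sM\delta'.
\end{equation}
The first stage of the lift can be changed by any element of $\HH^2(B,\Hom_{\Gamma'}(\sM,\sM W'))$, that is, by any morphism $\Theta\sM\to\sM W'[2]$. This changes $\gamma$ by the $H^{-2}$ of that morphism. The maps so obtained are exactly those which annihilate $\delta\sM$, so every solution of \eqref{compat} comes from a lift.

By Nakayama's lemma, $\gamma$ is invertible if and only if $\Gamma\lot_B\widetilde\sM=\sM$. In that case $-\lot_B\widetilde\sM$ is admissible, with right adjoint $\RHom_{B'}(\widetilde\sM,-)$. For instance $(\tau_{\le-1}B')[-1]$ is such a lift of $W'$. Hence \eqref{compat} has an invertible solution $\gamma_n$ for each of the bimodules $W'^n$.

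\emph{Step 3.} Take any lift of $\sM$, and an isomorphism $\psi\colon W\sM\to\sM W'$. By Fitting's lemma $W\sM=\sM_1\oplus\sM_2$, where $\psi^{-1}\gamma$ is invertible on $\sM_1$ and nilpotent on $\sM_2$. Then $\gamma+\alpha$ is invertible, where $\alpha$ is the projection onto $\sM_2$ followed by $\psi$. Since $\gamma$ has perfect cone, $\sM_2$ is a perfect bimodule. By \eqref{res}, tensoring with $W'$ is a third syzygy functor on bimodules which are projective on the left. So $\sM_2W'^n$ is projective for $n\gg0$.

Tensoring with $W'$ kills extensions of such bimodules by projective ones. Indeed, an epimorphism with projective kernel becomes an isomorphism modulo projectives after taking syzygies, and an epimorphism with this property splits. By dimension shifting the same is true of classes in $\Ext^3$. Hence $(\alpha[3]\circ\delta\sM)W'^n=0$ for $n\gg0$, and then $\sM\gamma_n\circ(\gamma+\alpha)W'^n$ is an invertible solution of \eqref{compat} for $\sM W'^n$.
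\end{proof}

We now show that shift equivalences are compatible with blowing up.

\begin{prop}\label{layers}
Let $F$ be a shift equivalence from $R$ to $R'$, and suppose that $e\ge3$.\\
\textnormal{(1)} $F$ sends $\add P_{I_0}$ into $\add P'_{I_0'}$, and $\cN(I\setminus I_0)$ into $\cN'(I'\setminus I_0')$.\\
\textnormal{(2)} There is a bijection $q\mapsto q'$ such that $F$ restricts to a shift equivalence from $R_q$ to $R'_{q'}$.\\
In particular $F$ respects the decomposition \eqref{decomp}.
\end{prop}
\begin{proof}
(1) Call $J\subset I$ \emph{closed} if $W$ preserves $\add P_J$. By self-adjointness this holds if and only if $W$ preserves $\cN(I\setminus J)$, so $I_0$ is closed. Let $FJ$ index the indecomposable summands of $F(P_J)$. Since $W$ is invertible on $L_\QQ$, the rules $J\mapsto FJ$ and $J'\mapsto GJ'$ are inverse isomorphisms between the posets of closed sets.

Let $J$ be closed. For $X\in\cN(I\setminus J)$, the faithful functor $G$ embeds $\Hom(FP_J,FX)$ in $\Hom(W^nP_J,W^nX)=0$. So $F$ sends $\cN(I\setminus J)$ into $\cN'(I'\setminus FJ)$, and $F^R$ sends the latter back into the former. The restriction of $F$ is therefore admissible, and it is bijective on $K_0\otimes\QQ$. By Lemma~\ref{WOmega}(2), applied to the components of the subgraphs $I\setminus J$ and $I'\setminus FJ$, it conjugates the syzygy operators of these two subgraphs.

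Let $\nu(J)$ be the multiplicity of the eigenvalue $e-1$ in the syzygy operator of $I\setminus J$. We have shown that $\nu(FJ)=\nu(J)$, and clearly $\nu(I_0)=\nu(\emptyset)-1$. By Proposition~\ref{structure}(3), if $i\in I_p$ then $WE_i^*$ involves every $E_j^*$ with $i\neq j\in I_p$, and involves only the layers of $p$ and its ancestors. So the minimal non-empty closed sets are layers, and $I_0$ is one of them. It remains to prove that any other closed layer $J=I_p$ has $\nu(J)\le\nu(\emptyset)-2$.

We need the fact that $x>0$ and $\chi(x)=1$ imply $x\le Z$. To see this, write $x=b+x_1$ and $Z=b+x_2$ with $b=\min(x,Z)>0$. Then $\chi(b)+\chi(Z+x_1)=2+(x_1,x_2)\le2$, whereas $\chi(Z+x_1)\ge2$ if $x_1\ne0$.

On the span of $\{E_i^*\}_{i\in J}$, the eigenvalues of $W$ are $e_p-1$ and possibly $-1$. Also $(Z,-)$ is a non-zero eigenfunctional on this span with eigenvalue $e-1$. So $e_p=e$. Let $0=p_0,\dots,p_s=p$ be the path from the root. Then $\kappa(Z_{p_t})=\kappa(Z)>0$ for all $t$, so each $T_{p_t}$ contains all the curves with $\kappa(E_i)>0$.

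Let $x$ be the fundamental cycle of a component of $I\setminus J$ which contributes to $\nu(J)$, so that $\kappa(x)=\kappa(Z)$. Then $x+Z_{p_t}\not\le Z$, so $\chi(x+Z_{p_t})\geq2$ and $(x,Z_{p_t})\ge0$. But for $i\in J$ the vector $(1+W)E_i^*$ is orthogonal to $x$, and it is a combination of the $Z_{p_t}$ with positive coefficients. Hence $(x,Z_{p_t})=0$ for all $t$. By induction on $t$, the support of $x$ lies in $T_{p_t}\setminus I_{p_t}$. So our component is the graph of a child of $p$, and $\nu(J)\le\nu(\emptyset)-(s+1)$, as required.\\
(2) By (1) and Proposition~\ref{structure}(2), $F$ and $G$ restrict to admissible functors for $I\setminus I_0$ and $I'\setminus I_0'$, which satisfy the four relations for $\bigoplus W_q$. The summands of the objects $F(\overline P_{T_q})$ exhaust the indecomposable projectives. There are no non-zero maps between these objects for distinct $q$, since $G$ is faithful. So each $T_q$ gives rise to a non-empty union of components of $I'\setminus I_0'$, and these unions are disjoint. By symmetry each is a single component.
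\end{proof}

\section{Cyclic Homology and the Intersection Form}
In this section $F$ is a shift equivalence from $R$ to $R'$, and $e\ge3$. The example $F=W$ shows that $F$ need not be an isometry on $L$. Our aim is the following.

\begin{thm}\label{isometry}
$F$ restricts to an isometry $U\to U'$.
\end{thm}

The proof needs three lemmas. The first transfers $F$ to the curve $C$.

By Theorem~\ref{tilt}(3), $\cO_C\oplus\bigoplus\cV_i$ is a tilting bundle on $C$. Put $\Gamma_0=\End_C(\bigoplus\cV_i)=\End(P_{I_0})$. The complexes on $C$ with no hypercohomology form the category $\Db(\md\Gamma_0)$, the sheaves among them form $\md\Gamma_0$, and $g_*\colon\cN\to\md\Gamma_0$ is the quotient by $\cN(I\setminus I_0)$. By Proposition~\ref{layers}, $F$, $G$ and $W$ induce exact functors $F_0$, $G_0$ and $W_0$ on these quotients, which preserve projectives. The same holds for the dg functor $F^t=\DD F^R\DD\colon\cD'\to\cD$, because $F^R$ sends $\add\DD P'_{I_0'}$ into $\add\DD P_{I_0}$. Note that $F^t$ acts on $K_0(\proj\Gamma')$ by the adjoint $F^\dagger$ of $F$.

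Using the tilting bundles, we identify kernels in $\Db(\coh C\times C')$ with complexes of bimodules over finite dimensional algebras. Juxtaposition now denotes the derived tensor product. A complex of bimodules is \emph{biperfect} if it is perfect on each side. A \emph{stable} morphism is a morphism in the Verdier quotient of the biperfect complexes by the perfect complexes of bimodules. Let $\rho\colon\Db(\coh C)\to\Db(\md\Gamma_0)$ be the projection which kills $\cO_C$, and let $\Phi$ be the kernel of $F_0\circ\rho\colon\Db(\coh C)\to\Db(\coh C')$.

\begin{lemma}\label{Phi}
\textnormal{(1)} $\Phi$ is biperfect and stably invertible. It induces an equivalence $\Dsg(C)\to\Dsg(C')$ which commutes with $-\otimes\cO(1)$.\\
\textnormal{(2)} The transpose of $\Phi$ is the kernel of $F^t_0\circ\rho'$.
\end{lemma}
\begin{proof}
(1) As an endofunctor, $\rho$ has kernel the cone of $\cO_{C\times C}\to\cO_\Delta$. This is biperfect and stably trivial. So $\Phi$ is biperfect, and $\rho$ is a stable inverse to the inclusion of $\Db(\md\Gamma_0)$. For $\cV\in\proj\Gamma_0$ and $X\in\md\Gamma_0$, \eqref{ext2} gives
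\[
\Hom(W_0\cV,X)=\Ext^2_Y(\iota_*\cV,\iota_*X)=\Ext^1_C(\cV(1),X).
\]
Now $\cV(1)$ is globally generated, so $W_0\cV$ is naturally isomorphic to the kernel of $H^0(\cV(1))\otimes\cO_C\to\cV(1)$, which is $\rho(\cV(1))[-1]$. Hence $W_0\circ\rho$ is stably isomorphic to $\cO_\Delta(1)[-1]$, and the claims follow from the four relations.\\
(2) Both functors kill $\cO_{C'}$ and take values in $\Db(\md\Gamma_0)$. By Serre duality, $H^1(\cV_i\otimes g_*X)$ is dual to $\Hom(X,\DD P_i)$. Hence $H^1(F_0^t\cV'\otimes X)\cong H^1(\cV'\otimes F_0X)$, naturally in $\cV'\in\proj\Gamma_0'$ and $X\in\md\Gamma_0$. This identity characterizes the transpose.
\end{proof}

We identify $U$ with the classes of rank zero in $K_0(\proj\Gamma_0)_\QQ$. Equivalently, these are the classes in $K_0(\perf C)_\QQ=(\ZZ\oplus\Pic C)_\QQ$ whose rank and Euler characteristic vanish. The duality $(-)^\vee$ acts on them by $-1$. Let $\perf_CY$ denote the perfect complexes on $Y$ supported on $C$.

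\begin{lemma}\label{dies}
The map $\iota_*\colon U\to K_0(\perf_CY)_\QQ$ is zero.
\end{lemma}
\begin{proof}
A line bundle on a curve $D$ with $H^1(\cO_D)=0$ is determined by its degrees on the components. So the image of $U$ consists of combinations of general points $y_i\in C_i$, with coefficients summing to zero. Since $Y$ has rational singularities, we can choose $n$ such that every $nC_i$ is Cartier. The Cartier divisors on the curve $nC_i$ have proportional classes in $K_0(\perf nC_i)_\QQ$, so they give multiples of $[y_i]$ in $K_0(\perf_CY)_\QQ$. If $C_i$ meets $C_l$, then $nC_i\cap nC_l$ is a Cartier divisor on both curves. Comparing Euler characteristics gives $[y_i]=[y_l]$, and $C$ is connected.
\end{proof}

Hochschild homology in high degrees is invariant under singular equivalences of Morita type \cite{Wa}. We need a version with coefficients and with uniform bounds. Let $\sX$ be a complex of $A$-$A'$-bimodules which is perfect on the left, where $A$ and $A'$ are finite dimensional. Let $a(\sX)$ be the largest $j$ such that $H_j(M\lot_A\sX)\ne0$ for some $M\in\md A$. Then $a(\sX_1\sX_2)\le a(\sX_1)+a(\sX_2)$. Call $\sX$ \emph{negligible} if it lies in the thick subcategory generated by the $A\otimes_kM'$ with $M'\in\md A'$. A \emph{weak} morphism is a morphism in the quotient of the left perfect complexes by the negligible ones. Tensor products descend to these quotients. If $A=A'$ we write $\HH_j(\sX)$ for $\HH_j(A,\sX)$.

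\begin{lemma}\label{weak}
\textnormal{(1)} Between biperfect complexes, weak and stable morphisms are the same.\\
\textnormal{(2)} The functor $\HH_j$ extends to weak morphisms between complexes $\sX$ with $a(\sX)<j$. The symmetry $\HH_j(\sX_1\sX_2)\cong\HH_j(\sX_2\sX_1)$ is natural for weak morphisms in either variable, provided that $a(\sX_1)+a(\sX_2)<j$ at both source and target.
\end{lemma}
\begin{proof}
(1) Let $\Omega^s$ be the $s$th syzygy in the bar resolution of $A$, and put $\Sigma_s=\Omega^s[s]$. The maps $A\to\Sigma_1\to\Sigma_2\to\cdots$ have perfect cones and vanish as maps of left modules. So the system $\Sigma_s\sX$ is ind-zero if $\sX$ is negligible. Hence both kinds of morphisms $\sX\to\sX'$ are given by $\varinjlim\Hom(\sX,\Sigma_s\sX')$.\\
(2) Let $\Sigma_s^*$ be the dual of $\Sigma_s$ as a right module. It is projective on the left and sits in homological degree $-s$. The cone of $\Sigma_{s+1}^*\to\Sigma_s^*$ is a sum of copies of $(A\otimes_kDA)[-s]$, where $DA=\Hom_k(A,k)$, and the Hochschild complex of $(A\otimes_kDA)\sX$ is $DA\lot_A\sX$. So $\HH_j(\Sigma_s^*\sX)$ is independent of $s\gg0$, and equals $\HH_j(\sX)$ if $j>a(\sX)$. This limiting value is a homological functor of $\sX$ which vanishes on each $A\otimes_kM$, so it is defined on weak morphisms.

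Finally $\Hom(\sX,\Sigma_s\sX')=\Hom(\Sigma_s^*\sX,\sX')$. So each weak morphism is a roof $\sX\leftarrow\Sigma_s^*\sX\to\sX'$ of actual morphisms with $a(\Sigma_s^*\sX)\le a(\sX)$, and the naturality follows.
\end{proof}

We next recall the filtration that we use. A \emph{pair} is a dg functor $\mathcal A\to\mathcal B$. We replace $\mathcal B$ by the dg category having the objects of $\mathcal A$ and the morphisms between their images, and choose a model in which $\mathcal A\subset\mathcal B$. The \emph{normal bimodule} of the pair is $N=(\mathcal B/\mathcal A)[1]$. Let $\Fil_n$ be the span of the Hochschild chains of $\mathcal B$ having at most $n$ entries outside $\mathcal A$. This is an exhaustive filtration by mixed complexes, and $\Fil_0$ is the mixed complex of $\mathcal A$. It is functorial in the pair, and is unchanged on passing to opposite categories.

The associated graded is the mixed complex of the trivial extension $\mathcal A\oplus N[-1]$. So by Goodwillie \cite{G1,G2}, for $n\ge1$ we have
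\begin{equation}\label{gr}
\HC_j(\gr_n)=\HH_{j+1}(N^n)_{\ZZ/n},\quad\text{and Connes' operator $\mathsf S$ vanishes on }\HC_*(\gr_n).
\end{equation}
Consider a morphism of pairs whose first component is $-\lot_A\sM\colon\perf A\to\perf A'$, and put $\sM^*=\RHom_{A'}(\sM,A')$. It gives a map $\theta\colon N\sM\to\sM N'$, and it acts on \eqref{gr} through the composite
\begin{multline}\label{transfer}
t(\sM,\theta)\colon\HH_*(N^n)\to\HH_*(N^n\sM\sM^*)\to\HH_*(\sM N'^n\sM^*)\\
\cong\HH_*(N'^n\sM^*\sM)\to\HH_*(N'^n)
\end{multline}
of the unit, $n$ applications of $\theta$, the symmetry and the counit.

\begin{proof}[Proof of Theorem~\ref{isometry}]
In this proof, \emph{large $j$} means that $j$ exceeds a bound which does not depend on $n$.

\emph{Step 1.} Consider the pairs
\[
\mathfrak P=(\iota_*\colon\perf C\to\perf_CY),\qquad\mathfrak K=(\iota_*\colon\perf\Gamma_0\to\perf_CY).
\]
The normal bimodule of $\mathfrak P$ is $N=\cO_\Delta(-1)$. The number $a(N^n)$, and its analogue on the right, are bounded independently of $n$. The normal bimodule of $\mathfrak K$ is the restriction of $N$. It is left perfect with $a\le0$, since the $\cV_i$ are vector bundles.

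By Proposition~\ref{structure}(1), $\mathfrak K$ is Morita equivalent to $\tau_{\le0}\mathcal E\to\mathcal E$, where $\mathcal E$ is the full dg subcategory of $\cD$ on $\add P_{I_0}$. So the dg functor $F$ gives the middle morphism in
\[
\mathfrak P\longleftarrow\mathfrak K\longrightarrow\mathfrak K'\longrightarrow\mathfrak P'.
\]
By Lemma~\ref{Phi} and its proof, the three underlying bimodules are biperfect and stably invertible. So their units and counits are weak isomorphisms. For $\mathfrak K\to\mathfrak P$ the map $\theta$ is induced by the counit, so it is a weak isomorphism too. By Lemma~\ref{weak} and \eqref{gr}, $\mathfrak K\to\mathfrak P$ is bijective on $\HC_j(\gr_n)$ for large $j$, and hence also on $\HC_j(\Fil_n/\Fil_0)$.

For large $j$ we therefore obtain maps
\[
\xi_F\colon\HC_j(\Fil_n/\Fil_0)(\mathfrak P)\to\HC_j(\Fil_n/\Fil_0)(\mathfrak P'),
\]
which are compatible as $n$ varies. By Lemma~\ref{weak}(2), for large $j$ formula \eqref{transfer} makes sense when $\theta$ is only a weak morphism and $\sM^*$ is replaced by a stable inverse $\sM^{-1}$. It remains compatible with composition. So on $\gr_n$ the map $\xi_F$ is induced by $t(\Phi,\theta)$, for a single weak morphism $\theta\colon N\Phi\to\Phi N'$. By Lemma~\ref{weak}(1), $\theta$ is a stable morphism.

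\emph{Step 2.} By Lemma~\ref{Phi}(2), the same construction gives $\xi_{F^t}$, with the transpose of $\Phi$ in place of $\Phi$. The dualities $(-)^\vee$ on $C$ and $\mathbf{R}\mathcal{H}om_Y(-,\cO(1))[1]$ on $Y$ identify $\mathfrak P$ with its opposite. So they induce a filtered automorphism $\sigma$ of its mixed complex, which acts on \eqref{gr} by transposition of kernels. Put
\[
\xi=\sigma^{-1}\circ\xi_{F^t}\circ\sigma'\circ\xi_F .
\]
We claim that there is a finite set $\Xi\subset k$ such that, for large $j$ and all $n\geq1$, each eigenvalue of $\xi$ on $\HC_j(\gr_n)$ is the $n$th power of an element of $\Xi$.

On $\gr_n$ the map $\sigma^{-1}\xi_{F^t}\sigma'$ is induced by the mirror image of \eqref{transfer}, namely
\[
\HH_*(N'^n)\to\HH_*(\Phi^{-1}\Phi N'^n)\to\HH_*(\Phi^{-1}N^n\Phi)\cong\HH_*(\Phi\Phi^{-1}N^n)\to\HH_*(N^n),
\]
for a stable morphism $\theta'\colon\Phi N'\to N\Phi$. Here stable morphisms act through the mirror image of Lemma~\ref{weak}. Write $\theta'$, the unit and the counit as roofs of biperfect complexes. The composite is then made of the symmetry and $n+2$ of these three roofs, each tensored with biperfect complexes whose left and right numbers $a$ are bounded independently of $n$. For large $j$, both versions of Lemma~\ref{weak} evaluate such a roof by inverting the same actual map. So the two versions agree here.

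We may thus compose with $t(\Phi,\theta)$, and we find that $\xi$ is induced by $\zeta^{\otimes n}$, where $\zeta$ is the stable endomorphism of $N$ with $\zeta\Phi=\theta'\circ\theta$. Write $\zeta=zN$, where $z$ is a stable endomorphism of $\cO_\Delta$. Endomorphism rings in the singularity category of a finite dimensional algebra are filtered colimits of finite dimensional algebras. So $f(z)=0$ for some non-zero polynomial $f$.

For large $j$, the element $z$ acts on the sheaf $\mathcal H_j=\mathbf{L}_j\Delta^*\cO_\Delta$, and $f(z)$ acts by zero. There is an exact sequence
\[
0\to H^1(C,\mathcal H_{j+1}(-n))\to\HH_j(N^n)\to H^0(C,\mathcal H_j(-n))\to0.
\]
Trivializing $\cO(1)$ locally shows that $\zeta^{\otimes n}$ acts on $\mathcal H_j(-n)$ by $z^n$. This proves the claim, with $\Xi$ the set of roots of $f$.

\emph{Step 3.} Fix a large $m$. The Chern character $\ch_m\colon U_k\to\HC_{2m}(\perf C)$ is injective, as one sees by passing to the semisimple quotient of the tilting algebra. Let
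\[
\partial\colon\HC_{2m+1}(\Fil_n/\Fil_0)(\mathfrak P)\to\HC_{2m}(\perf C)
\]
be the connecting map, and put $U_n=\{u\in U_k:\ch_m(u)\in\operatorname{im}\partial\}$. The image of $\iota_*$ generates $\perf_CY$ as a thick subcategory, so $\bigcup U_n=U_k$ by Lemma~\ref{dies}. On the other hand $U_n=0$ for $n\le m$. Indeed, if $\ch_m(u)=\partial h$ then $\ch_{m-n}(u)=\partial\mathsf S^nh=0$ by \eqref{gr}.

The map $\HC_*(\perf\Gamma_0)\to\HC_*(\perf C)$ is injective, since $\rho$ splits it. So if $\partial h=\ch_m(u)$ then $\partial\xi_Fh=\ch_m(Fu)$, and similarly for $F^t$. As $\sigma$ acts on $U$ by $-1$, we get $\partial\xi h=\ch_m(F^\dagger Fu)$. Hence $U_n/U_{n-1}$, with the operator $F^\dagger F$, is a subquotient of $\HC_{2m+1}(\gr_n)$ with the operator $\xi$.

So each eigenvalue $\mu$ of $F^\dagger F$ on $U$ equals $c^n$ for some $c\in\Xi$ and some $n>m$. As $m$ is arbitrarily large and $\Xi$ is finite, we have $\mu=c^n=c^{n'}$ for some $c$ and some $n\ne n'$. Thus $\mu$ is zero or a root of unity. But $F^\dagger F$ is self-adjoint and positive definite on $U$, so it is the identity.
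\end{proof}

\section{Recovering the Dual Graph}
We now come to the main result.

\begin{thm}\label{main}
Let $R$ be a rational surface singularity and $R'$ a normal surface singularity. If $\Dsg(R)$ and $\Dsg(R')$ are triangle equivalent, then $R'$ is rational, and there is a bijection $\varphi\colon I\to I'$ with $E_i\cdot E_j=E'_{\varphi i}\cdot E'_{\varphi j}$ for all $i,j\in I$.
\end{thm}

We call such a bijection a \emph{graph isomorphism}, and extend it linearly to $L_\QQ$. Lemma~\ref{top} will match the curves in $I_0$, and Lemma~\ref{glue} will control how they are attached to the rest of the graph. Part (3) of the latter is a numerical relative of \cite[3.1]{IW}.

\begin{lemma}\label{glue}
Let $a,b\in I$ satisfy $r_a=r_b=1$, and let $c\in\QQ$.\\
\textnormal{(1)} If $x$ is antinef and $x\equiv E_a^*\bmod L$, then $x\ge E_a^*$. In particular $E_a^*\notin L$.\\
\textnormal{(2)} If $E_a^*-E_b^*+cZ\in L$, then $c\in\ZZ$ and $a=b$.\\
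\textnormal{(3)} If $E_a^*+E_b^*+cZ\in L$, then there is a graph automorphism $\psi$ such that $\psi x\equiv-x+\frac2e(Z,x)Z\bmod L$ for all $x\in L^*$.
\end{lemma}
\begin{proof}
(1) For $0<\ell\in L$ we have $H^1(\cM_a^\vee|_\ell)=0$, so $\chi(\ell)\ge\ell_a$. Hence $(\ell,\ell)\ge2\chi(\ell)>\ell_a$. Write $x=E_a^*+\ell'-\ell$, where $\ell,\ell'\ge0$ have no common component. Then $0\le(x,\ell)\le\ell_a-(\ell,\ell)$, so $\ell=0$.\\
(2) We may assume that $0\le c<1$. Put $\ell=E_a^*-E_b^*+cZ$. By (1) both $\ell$ and $Z-\ell$ are $\ge0$. If $c>0$ then both are non-zero, since $(Z,\ell)=ce$. Further $(\ell,\ell)=\ell_a-\ell_b+c^2e\le1+c^2e$, so
\[
1=\chi(Z)\ge2+(\ell,Z-\ell)\ge1+c(1-c)e,
\]
which is absurd. So $c=0$. By symmetry $-\ell\ge0$ too, and so $\ell=0$.\\
(3) Again assume that $0\le c<1$. The cycle $E_a^*+E_b^*+cZ$ is antinef and non-zero, so it is $\ge Z$. Pairing with $Z$ gives $(1-c)e\le2$. Since $cZ\in L^*$, the numbers $(1-c)d_i$ with $i\in I_0$ are positive integers, and $\sum_{I_0}r_i(1-c)d_i\le2$. Hence $\sum_{I_0}r_i\le2$, and the $d_i$ with $i\in I_0$ are equal.

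For each $q$ and each $i\in I_0$, let $-u_{qi}\in L_q^*$ be the orthogonal projection of $E_i$. Then $u_{qi}=0$ unless $E_i$ meets $T_q$. In that case $u_{qi}$ is the dual basis vector of the curve that $E_i$ meets, and this curve has multiplicity one in $Z_q$, because $\chi(Z_q+E_i)\ge1$. Since $Z$ is orthogonal to $L_q$,
\begin{equation}\label{Zq}
\textstyle\sum_{j\in T_q}r_jE_j=\sum_{i\in I_0}r_iu_{qi}.
\end{equation}
These remarks hold for every $R$. In our situation, (1) shows that the right hand side is a sum of exactly two dual basis vectors of $L_q$. The first paragraph, applied to $R_q$ with $c=0$, gives $e_q=2$. So $T_q$ is a Dynkin diagram of $(-2)$-curves. Its opposition involution acts on $L_q^*/L_q$ by $-1$, and so by (2) it exchanges these two vectors.

Let $\psi$ be the opposition involution on each $T_q$, and let it exchange the elements of $I_0$ if there are two. It preserves adjacency, the $d_i$, and by \eqref{Zq} the $r_i$. So it is a graph automorphism. It fixes $Z$, and acts by $-1$ on $U$ and on each $L_q^*/L_q$. The formula now follows from \eqref{decomp}.
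\end{proof}

\begin{lemma}\label{top}
Let $F$ be a shift equivalence from $R$ to $R'$, with $e\ge3$. Then there are a bijection $\pi\colon I_0\to I_0'$ and a sign $\varepsilon$ such that for all $i\in I_0$:\\
\textnormal{(1)} $r_i=r'_{\pi i}$, and $FE_i\equiv\varepsilon E'_{\pi i}$ modulo $\ZZ Z'+\bigoplus L'_{q'}$.\\
\textnormal{(2)} $Fu_{qi}\equiv\varepsilon u'_{q',\pi i}$ modulo $L'_{q'}$, for all $q$.\\
\textnormal{(3)} $d_i=d'_{\pi i}$ if $r_i>1$.\\
\textnormal{(4)} $E_i\cdot E_l=E'_{\pi i}\cdot E'_{\pi l}$ for all $l\in I_0\setminus\{i\}$.\\
If $I_0$ consists of two curves of multiplicity one, then either bijection can be used.
\end{lemma}
\begin{proof}
\emph{Step 1.} Let $\eta_i$ be the generic point of $C_i$, and let $\cS\subset\Dsg(C)$ consist of the objects which are perfect at every $\eta_i$. We claim that $X\in\cS$ if and only if $X\cong X(1)$. If $X\in\cS$, then a general section of $\cO(1)$ gives a map $X\to X(1)$ with perfect cone. Conversely, a morphism in $\Dsg(C)$ induces maps on the sheaves $\mathcal Tor_n(-,\cO_{C_i})$ for $n\gg0$. If $X$ is not perfect at $\eta_i$ then $\mathcal Tor_n(X,\cO_{C_i})$ has positive rank on $C_i$, so it is not isomorphic to its twist. This proves the claim. By Lemma~\ref{Phi} it follows that $\Phi(\cS)=\cS'$.

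\emph{Step 2.} The quotient $\Dsg(C)/\cS$ is $\prod\Dsg(\cO_{C,\eta_i})$, and $\cO_{C,\eta_i}$ is a quotient of length $r_i$ of a discrete valuation ring. So the $i$th factor is zero if $r_i=1$. Otherwise it is connected with $r_i-1$ indecomposable objects, and those whose endomorphism ring is a field are the modules of lengths $1$ and $r_i-1$. Hence $\Phi$ gives a matching $i\mapsto i'$ of the non-reduced components, with $r_i=r'_{i'}$. Further $X=\Phi(\cO_{C_i})$ is the residue field or its syzygy at $\eta_{i'}$, and is perfect at the other generic points.

A non-zero section of $\cO_{C_i}(1)$ gives a morphism $X\to X(1)$ which is invertible at $\eta_{i'}$. For $n\gg0$ the sheaf $\mathcal Tor_n(X,\cO_{C'_{i'}})$ has rank one, so modulo torsion it is a line bundle. We obtain a linear injection
\begin{equation}\label{sections}
H^0(\cO_{C_i}(1))\to H^0(\cO_{C'_{i'}}(1)).
\end{equation}
Thus $d_i\le d'_{i'}$, and equality holds by symmetry.

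\emph{Step 3.} To $x\in L$ attach the function $y_i=x_i/r_i$ on $I_0$. This identifies $\overline L=L/(\ZZ Z+\bigoplus L_q)$ with $\bigoplus r_i^{-1}\ZZ$ modulo integer constants. Taking lengths at the $\eta_i$ gives each object of $\Dsg(C)$ a class in $\overline L$. The classes of objects of $\cS$ form the subgroup $\overline L_0$ of integer valued functions.

We have $FZ=\lambda Z'$ for some $\lambda$. The ideal sheaf of a point of $C$ lies in $\md\Gamma_0$ and is generically free of rank one, so $\lambda\in\ZZ$ by Step 1. Hence $F$ induces an isomorphism $\overline L\to\overline L'$ which is compatible with $\Phi$, and it sends $\overline L_0$ onto $\overline L_0'$.

Orthogonal projection embeds $\overline L_0$ in $U$, where its norm is
\begin{equation}\label{weights}
\sum_{\{i,l\}}w_{il}(y_i-y_l)^2,\qquad w_{il}=r_ir_l\Big(E_i\cdot E_l+\sum_q(u_{qi},u_{ql})+\frac{d_id_l}{e}\Big)>0 .
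\end{equation}
By Theorem~\ref{isometry}, $F$ preserves this norm. We now use the classical rigidity of obtuse superbases (see \cite{CS}). By \eqref{weights}, the shortest vectors in the non-zero classes of $\overline L_0/2\overline L_0$ are exactly the characteristic functions of the non-empty proper subsets of $I_0$. The non-zero functionals which take values in $\{0,\pm1\}$ on all of these are the $y_i-y_l$. They form a root system of type $A$, and isomorphisms of such root systems are permutations up to sign. So there are $\pi$ and $\varepsilon$ such that $F$ sends the characteristic function $\mathbf 1_i$ to $\varepsilon\mathbf 1_{\pi i}$, and then
\begin{equation}\label{weq}
w_{il}=w'_{\pi i,\pi l}.
\end{equation}

Consequently $FE_i$ has function $\varepsilon r_i^{-1}\mathbf 1_{\pi i}+c_i$ for some constant $c_i$. By Steps 1 and 2, this function is integer valued if $r_i=1$. If $r_i>1$, it is integer valued except at $i'$, where it is congruent to $\pm r_i^{-1}$. There are three cases.
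\begin{itemize}
\item If $|I_0|\ge3$, this forces $c_i\in\ZZ$, and $\pi i=i'$ whenever $r_i>1$.
\item If $|I_0|=2$, then both bijections can serve as $\pi$, with opposite signs. We choose one which extends the matching, and then again $c_i\in\ZZ$.
\item If $|I_0|=1$, then $\varepsilon$ is so far arbitrary, and we choose it so that $c_i\in\ZZ$.
\end{itemize}
This proves (1) and (3). Projecting to $L'_{q'}$ gives (2).

\emph{Step 4.} Since $F$ is bijective on $L_q^*/L_q$, part (2) and Lemma~\ref{glue}(1) show that $q\in C_i$ if and only if $q'\in C'_{\pi i}$. The other points at which components of $C$ meet are the images of the points $E_i\cap E_l$. We call them \emph{crossings}.

The category $\Dsg(C)$ is idempotent complete, being the singularity category of a finite dimensional algebra \cite[2.4]{Ch}. So $\cS=\bigoplus_x\cS_x$, where $\cS_x$ is the thick subcategory generated by the closed point $x$; up to summands it depends only on $\cO_{C,x}$ \cite{Or}. View $U$ as the space of functions on $I_0$ modulo constants. The classes of objects of $\cS_x$ lie in the subspace $U_x$ of functions which are constant on the connected components of $C\setminus x$. As the dual graph is a tree, $U=\bigoplus U_x$. So these classes span $U_x$.

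Let $x$ be a crossing of $C_i$ and $C_l$. Then $\cO_{C,x}$ is a hypersurface, so $\cS_x$ has no non-zero proper thick subcategory \cite{Ta}. Hence $\Phi(\cS_x)$ lies in a single $\cS'_{x'}$, and $F(U_x)\subset U'_{x'}$. For each $q$, a non-zero element of $U_x$ is constant on the components through $q$. So $x'$ is not one of the $q'$, and must be a crossing. Then $\Phi(\cS_x)=\cS'_{x'}$, so $\Phi$ also matches the orthogonal complements of these subcategories in $\cS$ and $\cS'$. The classes of objects in the complement of $\cS_x$ span the hyperplane $y_i=y_l$. Therefore $x'$ is the crossing of $C'_{\pi i}$ and $C'_{\pi l}$. Together with the same argument for $\Phi^{-1}$, this proves (4).
\end{proof}

To make the induction work, we keep track of the action on $L^*/L$.

\begin{prop}\label{induction}
For every shift equivalence $F$ from $R$ to $R'$, there are a graph isomorphism $\varphi$, a sign $\varepsilon$ and $c\in\QQ$ such that
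\[
Fx\equiv\varepsilon\varphi x+c(Z,x)Z'\mod L'\qquad\text{for all }x\in L^*.
\]
\end{prop}
\begin{proof}
Suppose that $e=2$. Then both rings are Gorenstein and all curves are $(-2)$-curves. So $W=\Omega$ is an equivalence, and hence so is $F\colon\cN\to\cN'$. It matches the simple objects and preserves $\Ext^1$, so it acts on $L$ by a graph isomorphism.

Now let $e\ge3$, and argue by induction on $|I|$. Take $\pi$ and $\varepsilon$ from Lemma~\ref{top}. By Proposition~\ref{layers}(2) and induction, the restriction of $F$ to each $R_q$ has data $(\varphi_q,\varepsilon_q,c_q)$ as in the statement. Choose $i\in I_0$ with $u_{qi}\ne0$. By Lemma~\ref{top}(2),
\begin{equation}\label{attach}
\varepsilon_q\varphi_qu_{qi}-\varepsilon u'_{q',\pi i}+c_qZ'_{q'}\in L'_{q'}.
\end{equation}
If $\varepsilon_q=-\varepsilon$, then Lemma~\ref{glue}(3) provides an automorphism $\psi$ of $T'_{q'}$. Replacing $\varphi_q$ by $\psi\varphi_q$ reverses $\varepsilon_q$, at the cost of changing $c_q$. So we may assume that $\varepsilon_q=\varepsilon$. Now \eqref{attach} holds for every $i$ with $u_{qi}\ne0$, and Lemma~\ref{glue}(2) gives
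\begin{equation}\label{attached}
c_q\in\ZZ\qquad\text{and}\qquad\varphi_qu_{qi}=u'_{q',\pi i}\quad\text{for all }i\in I_0.
\end{equation}
Let $\varphi\colon I\to I'$ be the union of $\pi$ and the $\varphi_q$. It preserves adjacency, by \eqref{attached} and Lemma~\ref{top}(4). It preserves all the $r_i$, by Lemma~\ref{top}(1) and \eqref{Zq}.

We claim that we can arrange $d_i=d'_{\pi i}$ for all $i\in I_0$. By \eqref{weights}, \eqref{weq}, \eqref{attached} and Lemma~\ref{top}(4), we have $d_id_l=d'_{\pi i}d'_{\pi l}$ for $i\ne l$. This proves the claim if $|I_0|\ge3$. Further $\sum r_id_i=e=\sum r_id'_{\pi i}$. Together with Lemma~\ref{top}(3), this proves the claim in all other cases, except when $I_0$ consists of two curves of multiplicity one. In that case the two pairs of degrees have the same sum and the same product, so the claim holds for one of the two permitted choices of $\pi$.

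The number $E_i^2$ is determined by $d_i$, $r_i$ and the multiplicities of the neighbours of $E_i$. So $\varphi$ is a graph isomorphism. By Lemma~\ref{top}(1) the map $F-\varepsilon\varphi$ vanishes on $U$. It sends $Z$ into $\QQ Z'$, and by \eqref{attached} it sends each $L_q^*$ into $L'_{q'}$. The component of any $x\in L^*$ in $(L_q)_\QQ$ lies in $L_q^*$, so the congruence follows from \eqref{decomp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For a normal surface singularity, the Grothendieck group of the singularity category is the divisor class group. This is finite if and only if the singularity is rational \cite[\S17]{Li}. So $R'$ is rational, and we apply Propositions~\ref{lift} and~\ref{induction}.
\end{proof}

\begin{cor}
Let $R$ and $R'$ be as in Theorem~\ref{main}, with $\Dsg(R)\simeq\Dsg(R')$.\\
\textnormal{(1)} The triangulated categories $\sSCM(R)$ and $\sSCM(R')$ are equivalent.\\
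\textnormal{(2)} If $k=\mathbb{C}$, then the links of $R$ and $R'$ are diffeomorphic as oriented manifolds.\\
\textnormal{(3)} If $R$ is taut, that is, determined by its dual graph, then $R\cong R'$. This applies to $R=\mathbb{C}[[x,y]]^G$ for every finite subgroup $G\le\mathrm{GL}(2,\mathbb{C})$ such that $R$ is singular.
\end{cor}
\begin{proof}
(1) By \cite{IKWY}, $\sSCM(R)$ is the sum of the singularity categories of the Kleinian singularities given by the connected configurations of $(-2)$-curves. So it depends only on the dual graph.\\
(2) The link is the boundary of the plumbing along the dual graph.\\
(3) Quotient singularities are taut \cite{Br}.
\end{proof}

\begin{remark}
When both rings are known to be rational, the distinguished triangles of $\Dsg(R)$ play no role. By Proposition~\ref{lift}, any $k$-linear equivalence which commutes with the shift is enough.
\end{remark}

Finally, we show that $\Dsg(R)$ can carry strictly more information than the dual graph.

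\begin{example}\label{cross}
Consider the graph in which a $(-3)$-curve $E_1$ meets four disjoint $(-2)$-curves. Any four distinct points of $E_1$ occur as the points of intersection. We claim that $\Dsg(R)$ determines this set up to automorphisms of $\mathbb{P}^1$, so that this single graph gives infinitely many inequivalent singularity categories.

Here $I_0=\{1\}$ and $r_1=d_1=2$, and our four points are the singular points $q$ of $Y$, which are of type $A_1$. Every local ring of $C$ is a hypersurface. So, as in Step 4 of Lemma~\ref{top}, an equivalence gives a bijection $\beta\colon C_1\to C_1'$ on closed points with $\Phi(\cS_x)=\cS'_{\beta x}$. Let $s_x$ be a section of $\cO_{C_1}(1)$ with divisor $2x$. Its cone lies in $\cS_x$, so its image $s_x'$ under \eqref{sections} has divisor $2\beta x$. At the generic point, $\Phi$ induces an isomorphism of function fields which sends $s_x/s_y$ to $s'_x/s'_y$. So $\beta$ is an isomorphism of curves.

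Let $E_j$ be the curve over $q$, and $E'_{j'}$ the curve over $q'$. By \eqref{FG}, $g_*P_j$ is the restriction to $C$ of the reflexive sheaf $g_*\cM_j^\vee$, so it is a non-zero object of $\cS_q$. By Proposition~\ref{layers} we have $F(P_j)\in\add(P_1'\oplus P'_{j'})$. Hence $\beta q=q'$, as required.
\end{example}

\end{document}
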